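# SPARSE DETERMINISTIC POTENTIALS WITH PURE POINT SPECTRUM

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study half-line Schrödinger operators
$$(Hu)(x)=u(x+1)+u(x-1)+V(x)u(x),\qquad V=\sum_n v_n\delta_{x_n},$$
with bounded barriers at non-random positions. If the gaps between barriers increase, the transfer matrices grow, at almost every energy, exactly as they would for independent random phases. For almost every boundary condition this gives dense point spectrum when $x_n$ grows subexponentially. It gives the exact mobility edge and Hausdorff dimension when $x_n$ grows exponentially. We also prove localization for arbitrary gaps of polynomial size, and for barriers placed at the primes.

## 1. Introduction

This paper concerns the operators on $\ell^2(\mathbb N)$ given by
$$(H_\tau u)(x)=u(x+1)+u(x-1)+V(x)u(x),\qquad u(0)=\tau u(1),\quad \tau\in\mathbb R,\tag{1.1}$$
with
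$$V=\sum_{n\ge1}v_n\delta_{x_n},\qquad v_n\in\mathbb R,\quad \sup_n|v_n|<\infty .\tag{1.2}$$
Here $0=x_0<x_1<x_2<\dots$ are integers, and $\ell_n=x_n-x_{n-1}$ are the *gaps*. We write $H=H_0$, and $\mu_\tau$ for the spectral measure of $H_\tau$ and $\delta_1$. In all our theorems the gaps are unbounded, so $[-2,2]\subset\sigma_{ess}(H_\tau)$.

Sparse potentials have been a standard source of singular spectrum since the work of Pearson [18]. If the gaps are unbounded and $\inf|v_n|>0$, there is no absolutely continuous spectrum [21]. Very rapid growth of $x_n$ makes the spectrum in $(-2,2)$ singular continuous [15, 20, 23], while barriers that grow fast enough produce point spectrum [14].

For bounded barriers and at most exponential growth, the precise results have relied on displacing the barriers at random [5, 17, 26]. Put
$$\gamma_v(E)=\frac12\ln\Big(1+\frac{v^2}{4-E^2}\Big),\qquad \Gamma_n(E)=\sum_{j\le n}\gamma_{v_j}(E).\tag{1.3}$$
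The following theorem is due to Zlatoš [26].

**Theorem 1.1.** *Let $v_n=v\ne0$ and $x_n=\Lambda^n+\omega_n$, where $\Lambda\ge2$ is an integer and the $\omega_n$ are independent and uniform on $\{-n,\dots,n\}$. Almost surely, for a.e. $\tau$, the spectrum in $(-2,2)$ is pure point where $2\gamma_v>\ln\Lambda$. Where $2\gamma_v<\ln\Lambda$ it is singular continuous, of local dimension $1-2\gamma_v/\ln\Lambda$.*

For the non-random sequence $x_n=\Lambda^n$, [26] gives bounds on the dimension but not its value. To our knowledge it has remained open whether Theorem 1.1 holds without the displacements. The same goes for the spectral type when $x_n=n^2$ or when $x_n$ is the $n$-th prime. For the primes, the numerical study [7] suggested a localization–delocalization transition in the coupling. The Möbius potential, which is not sparse, was treated in [3].

We answer these questions. Our first hypothesis is a weak monotonicity of the gaps: for some $0\le\sigma<1$ and all large $n$,
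$$\ell_{n'}>\ell_n\quad\text{whenever}\quad n'\ge n+n^\sigma .\tag{1.4}$$
Let $T_n(E)$ be the transfer matrix across the sites $1,\dots,x_n$.

**Theorem 1.2.** *Assume* (1.4).

(i) *For a.e. $E\in(-2,2)$,*
$$\ln\|T_n(E)\|=\Gamma_n(E)+o(n).\tag{1.5}$$

(ii) *Suppose also that $|v_n|=v>0$ and $x_n^{1/n}\to\Lambda\in[1,\infty)$. Then for a.e. $\tau$ the following holds in $(-2,2)$.*

- *On $\{2\gamma_v>\ln\Lambda\}$ the spectrum is pure point, and the eigenfunctions satisfy $|\psi(x)|+|\psi(x+1)|=e^{-\gamma_v(E)n+o(n)}$ for $x_n\le x<x_{n+1}$.*
- *On $\{2\gamma_v<\ln\Lambda\}$ the spectrum is purely singular continuous, and for $\mu_\tau$-a.e. $E$ in this set*
$$\liminf_{\varepsilon\downarrow0}\frac{\ln\mu_\tau(E-\varepsilon,E+\varepsilon)}{\ln\varepsilon}=1-\frac{2\gamma_v(E)}{\ln\Lambda}.\tag{1.6}$$

For localization alone, monotonicity is not needed.

**Theorem 1.3.** *Let $\inf|v_n|>0$, and let $n^\epsilon\le\ell_n\le n^{1/\epsilon}$ for some $\epsilon>0$ and all large $n$. Then for a.e. $\tau$ the operator $H_\tau$ has pure point spectrum, and its eigenfunctions decay faster than any power.*

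**Theorem 1.4.** *Let $x_n$ be the $n$-th prime and $\inf|v_n|>0$. Then $n^{-1}(\ln\|T_n\|-\Gamma_n)\to0$ in measure on $(-2,2)$. For a.e. $\tau$ the operator $H_\tau$ has pure point spectrum, and its eigenfunctions are $O(\exp(-x^{1-\varepsilon}))$ for every $\varepsilon>0$.*

*Remarks.*

1. Condition (1.4) holds whenever the gaps are strictly increasing. It also holds for $x_n=[n^p]$ with any $p>1$: take $\sigma>2-p$. For barriers of height $v$ on the squares, the spectrum in $(-2,2)$ is thus pure point, with decay $e^{-(\gamma_v+o(1))\sqrt x}$.
2. The restriction to a.e. $\tau$ is unavoidable. For a dense $G_\delta$ set of $\tau$ there are no eigenvalues in $(-2,2)$ [6, 9].
3. The condition $\ell_n\to\infty$ alone does not imply localization; see Appendix 3.

Our method comes from Perelman's work [19] on Stark–Wannier operators, which builds on [4, 15]. There the eigenvalue equation is reduced to a recursion in $\mathbb C^2$ with small reflection coefficients and phases $\rho\Lambda^m$, and the spectral parameter $\rho$ serves as the random variable. The Prüfer phase is replaced by an expression involving only the last few steps. Oscillation in $\rho$ then gives a law of large numbers, and subordinacy theory gives the spectral type.

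The operator (1.1) leads to a recursion of the same form,
$$\chi(n)=S_n\,e^{ik\ell_n\sigma_3}\chi(n-1),\qquad S_n\in SU(1,1),\quad E=2\cos k,\tag{1.7}$$
where $\sigma_3=\operatorname{diag}(1,-1)$. Here, however, the reflections are not small and the frequencies need not be lacunary. Two observations compensate for this.

First, for most energies the product can be cut into short blocks at a cost of $O(1)$ per cut (Lemma 2.1). This is a version of the avalanche principle [8], averaged in energy and proved with fractional moments as in [1].

Second, the logarithmic norm of a block is, up to $O(1)$, the real part of a holomorphic function on a polydisc (Lemma 3.1). This is the mechanism behind the formula of Herman [10] and Avila–Bochi [2]. Only *positive* combinations of gaps then occur as frequencies. These rarely coincide for different blocks, so Weyl's mean square argument [25] applies.

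## 2. Reduction to a model system

### 2.1. Preliminary reductions

#### 2.1.1. From solutions to spectra

Consider
$$u(x+1)+u(x-1)+V(x)u(x)=Eu(x),\qquad x\ge1,\tag{2.1}$$
and put $\|u\|_L^2=\sum_{1\le x\le L}|u(x)|^2$. A solution $\psi\ne0$ is *subordinate* if $\|\psi\|_L/\|u\|_L\to0$ for every solution $u$ independent of $\psi$. Nonzero $\ell^2$ solutions are subordinate.

By [13], the absolutely continuous part of $\mu_\tau$ is carried by the energies with no subordinate solution. The singular part is carried by the energies at which the solution with $u(0)=\tau u(1)$ is subordinate. By [24], $\int\mu_\tau(A)\,d\tau=|A|$, so a fixed Lebesgue null set is $\mu_\tau$-null for a.e. $\tau$.

Suppose that a subordinate solution $\psi_E$ exists for a.e. $E$ in a Borel set $\Omega$. It follows that, for a.e. $\tau$, the measure $\mu_\tau$ is singular on $\Omega$, and $\psi_E$ satisfies the boundary condition for $\mu_\tau$-a.e. $E\in\Omega$. In particular, for a.e. $\tau$:

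(a) if $\psi_E\in\ell^2$ for a.e. $E\in\Omega$, the spectrum in $\Omega$ is pure point, with eigenfunctions among the $\psi_E$;

(b) if $\psi_E\notin\ell^2$ for a.e. $E\in\Omega$, the spectrum in $\Omega$ is purely singular continuous.

#### 2.1.2. Plane wave coordinates

Let $E=2\cos k$, with $k$ in a fixed compact interval $I\subset(0,\pi)$. In Sections 2 and 3 the constants $c,C$ depend only on $I$ and $\sup|v_n|$. Set
$$T[a,b]=\prod_{x=b}^{a}\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad U=\begin{pmatrix}e^{ik}&e^{-ik}\\1&1\end{pmatrix},$$
so that $T_n=T[1,x_n]$.

Conjugation by $U$ turns a free step into $e^{ik\sigma_3}$. A step at a barrier is a free step followed by $\begin{pmatrix}1&-v_n\\0&1\end{pmatrix}$. Hence
$$U^{-1}T[x_{n-1}+1,x_n]\,U=S_ne^{ik\ell_n\sigma_3},\qquad S_n=\begin{pmatrix}\bar s_n&\bar\rho_n\\ \rho_n&s_n\end{pmatrix},\tag{2.2}$$
where
$$\rho_n=-\frac{iv_n}{2\sin k},\qquad s_n=1+\rho_n,\qquad |s_n|^2-|\rho_n|^2=1,\qquad \ln|s_n|=\gamma_{v_n}(E).$$
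If $u$ solves (2.1), then $\chi(n)=U^{-1}(u(x_n+1),u(x_n))^T$ solves (1.7), and
$$c|\chi(n)|^2\le|u(x)|^2+|u(x+1)|^2\le C|\chi(n)|^2,\qquad x_n\le x<x_{n+1}.\tag{2.3}$$

### 2.2. Reduction to blocks

Let $D_n(E)=\det(E-H_{[1,x_n]})$, where $H_{[a,b]}$ is the restriction of $H$ to $[a,b]$. This is the upper left entry of $T_n$.

Fix an integer $r\ge3$. The $b$-th *block* consists of the barriers with indices $(b-1)r+1,\dots,br$. Its transfer matrix and its vector of gaps are
$$T^{(b)}=T[x_{(b-1)r}+1,\,x_{br}],\qquad \ell^{(b)}=(\ell_{(b-1)r+1},\dots,\ell_{br}).$$
For $n=Br$ we have
$$\ln|D_n|\le\ln\|T_n\|\le\sum_{b\le B}\ln\|T^{(b)}\|=:\ln|D_n|+Z_n .\tag{2.4}$$

**Lemma 2.1.** *For any positions $x_j$, any $r\ge3$ and any $n=Br$,*
$$\int_I\exp\Big(\frac{Z_n}{8B}\Big)dk\le C .$$

The next lemma, in the spirit of [14], produces a decaying solution from growth along a subsequence.

**Lemma 2.2.** *For a.e. $E\in\mathbb R$ there are a solution $\psi_E\neq0$ of* (2.1) *and a constant $C(E)$ such that*
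$$|\psi_E(y)|\le C(E)\,y^4\,|D_n(E)|^{-1}\qquad\text{whenever }y>x_n.$$

Both lemmas are proved in Appendix 1.

## 3. Analysis of the model system

### 3.1. The law of large numbers

Let $\mathcal N$ be a finite nonempty set of positive multiples of $r$, and let $\operatorname{Av}$ denote the arithmetic mean over $n\in\mathcal N$. Choose $n\in\mathcal N$ uniformly, and then $b\le n/r$ uniformly. Block $b$ is chosen with probability
$$\omega_b=\operatorname{Av}\Big(\frac rn\,\mathbf 1_{\{br\le n\}}\Big).$$
The positions enter our estimate only through
$$Q(\mathcal N,r)=\sup_{m,\,t}\ \sum_{b:\ m\cdot\ell^{(b)}=t}\omega_b .$$
Here $t\in\mathbb Z$, and $m$ runs over the nonzero vectors in $\mathbb Z^r$ with **nonnegative** entries. We write $|m|=\sum_j m_j$.

**Proposition 3.1.** *There is a constant $C_0$ with the following property. If $\delta>0$ and $r\ge\max(3,C_0/\delta)$, then*
$$-\delta\le\operatorname{Av}\frac{\ln|D_n|-\Gamma_n}{n}\le\operatorname{Av}\frac{\ln\|T_n\|-\Gamma_n}{n}\le\delta\tag{3.1}$$
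*for all $k\in I$ outside a set of measure at most*
$$Ce^{-\delta r/24}+e^{Cr^2}Q(\mathcal N,r).\tag{3.2}$$

The proof occupies the next two subsections.

### 3.2. A single block

**Lemma 3.1.** *For every $b$,*
$$\ln\|T^{(b)}\|=\Gamma_{br}-\Gamma_{(b-1)r}+\operatorname{Re}\sum_m c_{b,m}(k)e^{2ik\,m\cdot\ell^{(b)}}+O(1),\tag{3.3}$$
*where $m$ runs over the nonzero vectors with nonnegative entries. The coefficients satisfy $|c_{b,m}|+|c_{b,m}'|\le a_m$ on $I$, where $a_m$ does not depend on $b$ and $\sum_ma_m\le e^{Cr^2}$.*

*Proof.* Number the barriers of the block $1,\dots,r$. For $w\in\mathbb C^r$ put
$$M(w)=S_r\begin{pmatrix}w_r&0\\0&1\end{pmatrix}\cdots S_1\begin{pmatrix}w_1&0\\0&1\end{pmatrix}.$$
At $w_j=e^{2ik\ell_j}$ this is a unimodular multiple of $U^{-1}T^{(b)}U\in SU(1,1)$. The norm of a matrix in $SU(1,1)$ lies between the modulus of its lower right entry and twice that modulus. So at this point
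$$\ln\|T^{(b)}\|=\ln|M_{22}(w)|+O(1).$$

Apply the factors of $M(w)$ one after another to $(0,1)^T$, and let $\zeta_j$ be the ratio of the first component to the second after $j$ steps. With $\lambda_j=\rho_j/s_j$ and $\xi_j=w_j\zeta_{j-1}$ we get
$$\zeta_0=0,\qquad \zeta_j=\frac{\bar s_j}{s_j}\,\frac{\xi_j+\bar\lambda_j}{1+\lambda_j\xi_j},\qquad M_{22}(w)=\prod_{j=1}^r s_j(1+\lambda_j\xi_j).\tag{3.4}$$
On $I$ we have $|\lambda_j|\le\theta$ for a constant $\theta<1$. Put $\kappa=(1-\theta)/4$. We claim that
$$|\xi_j|<1,\quad|\zeta_j|\le1-\kappa^j\qquad\text{if }\ \max_i|w_i|\le1+\kappa^r.\tag{3.5}$$
The bound on $\zeta_0$ is trivial. If the bound on $\zeta_{j-1}$ holds, then
$$|\xi_j|\le1-\kappa^{j-1}+\kappa^r\le1-\tfrac12\kappa^{j-1}.$$
Consequently
$$1-|\zeta_j|\ge1-\frac{|\xi_j|+\theta}{1+\theta|\xi_j|}\ge\frac{1-\theta}{2}(1-|\xi_j|)\ge\kappa^j,$$
which proves (3.5).

It follows that
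$$\Phi(w,k)=\sum_{j=1}^r\ln(1+\lambda_j\xi_j)$$
is holomorphic in $w$ on the polydisc in (3.5). It vanishes at $w=0$ and is bounded by $Cr$.

Differentiate (3.4) in $k$ at fixed $w$. Since $|1+\lambda_j\xi_j|\ge1-\theta$, this gives $|\partial_k\zeta_j|\le C(1+|\partial_k\zeta_{j-1}|)$. Hence $|\Phi|+|\partial_k\Phi|\le C^r$.

Let $c_{b,m}(k)$ be the Taylor coefficients of $\Phi$ in $w$. By Cauchy's inequalities we may take $a_m=2C^r(1+\kappa^r)^{-|m|}$, and then
$$\sum_m a_m\le 2C^r(1+\kappa^{-r})^r\le e^{Cr^2}.$$
Finally, $\ln|M_{22}|=\sum_j\ln|s_j|+\operatorname{Re}\Phi$, which is (3.3). ∎

### 3.3. The sum over blocks

Set
$$F_m(k,k')=\sum_b\omega_b\,c_{b,m}(k')e^{2ik\,m\cdot\ell^{(b)}},\qquad \Sigma(k)=\sum_mF_m(k,k).$$

**Lemma 3.2.** $\ \int_I|\Sigma|^2dk\le e^{Cr^2}Q(\mathcal N,r)$.

*Proof.* Fix $m$ and $k'$, and group the blocks according to the integer $t=m\cdot\ell^{(b)}$. Parseval's identity and $\sum_b\omega_b=1$ give
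$$\int_0^\pi|F_m(k,k')|^2dk\le\pi a_m^2\sum_t\Big(\sum_{b:\,m\cdot\ell^{(b)}=t}\omega_b\Big)^2\le\pi a_m^2Q .$$
The same bound holds for $\partial_{k'}F_m$. For $k\in I$ we have
$$|F_m(k,k)|\le\int_I\big(|I|^{-1}|F_m(k,k')|+|\partial_{k'}F_m(k,k')|\big)dk'.$$
By Minkowski's inequality, the $L^2(I)$ norm of $F_m(k,k)$ is at most $Ca_m\sqrt Q$. It remains to sum over $m$. ∎

*Proof of Proposition 3.1.* By Lemma 3.1,
$$Y:=\operatorname{Av}\frac1n\Big(\sum_{b\le n/r}\ln\|T^{(b)}\|-\Gamma_n\Big)=\frac1r\operatorname{Re}\Sigma+O\Big(\frac1r\Big).$$
Take $C_0\ge3$ so large that the last term is at most $\delta/3$ in modulus. By Lemma 3.2 and Chebyshev's inequality, $|\Sigma|\le\delta r/3$ outside a set of measure $e^{Cr^2}Q$. Off that set, $|Y|\le2\delta/3$.

Lemma 2.1 and the convexity of the exponential give
$$\int_I\exp\Big(\frac r8\operatorname{Av}\frac{Z_n}{n}\Big)dk\le C.$$
So $\operatorname{Av}(Z_n/n)\le\delta/3$ outside a set of measure $Ce^{-\delta r/24}$. Now (3.1) follows from (2.4). ∎

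## 4. End of the proofs

Countably many intervals $I$ exhaust $(0,\pi)$, so it suffices to work on one of them. Constants may now depend on the sequences $x_n$ and $v_n$. By (2.2),
$$\big|\ln\|T_{n+1}\|-\ln\|T_n\|\big|+|\Gamma_{n+1}-\Gamma_n|\le C.\tag{4.1}$$

### 4.1. Proof of Theorem 1.2

Take $\mathcal N=\{n\}$. Let $b<b'\le n/r$, with $b$ larger than a fixed constant and $(b'-b)r\ge n^\sigma$. By (1.4), each entry of $\ell^{(b')}$ exceeds the corresponding entry of $\ell^{(b)}$. Since $m$ is nonzero with nonnegative entries, $m\cdot\ell^{(b')}>m\cdot\ell^{(b)}$. So at most $Cn^\sigma$ blocks share a value of $m\cdot\ell^{(b)}$, and
$$Q(\{n\},r)\le Cr\,n^{\sigma-1}.$$

Let $r_j=[j^{1/8}]$, and let $n_j$ be the least multiple of $r_j$ with $n_j\ge e^{\sqrt j}$. For fixed $\delta$ and large $j$, the quantity (3.2) is at most
$$Ce^{-\delta r_j/24}+Cr_j\exp\big(Cj^{1/4}-(1-\sigma)\sqrt j\,\big),$$
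which is summable in $j$. The Borel–Cantelli lemma gives (1.5) along $n_j$ for a.e. $k$. Since $n_{j+1}/n_j\to1$, (4.1) extends it to all $n$. This proves (i).

We turn to (ii). Fix $E$ satisfying (1.5), and write $\gamma=\gamma_v(E)>0$. Ruelle's deterministic Oseledets theorem [22] applies to any bounded sequence $A_n\in SL(2,\mathbb R)$ with $n^{-1}\ln\|A_n\cdots A_1\|\to\gamma>0$. It says that the vectors on one line have exponent $-\gamma$ and all other vectors have exponent $\gamma$. Hence there is a solution $\psi_E$ with $|\chi(n)|=e^{-\gamma n+o(n)}$, while every solution $u$ independent of it has $|\chi(n)|=e^{\gamma n+o(n)}$.

If $2\gamma>\ln\Lambda$, then (2.3) and $x_n=\Lambda^ne^{o(n)}$ give $\psi_E\in\ell^2$. Statement (a) of 2.1.1 then proves the first assertion.

Now let $\nu:=2\gamma/\ln\Lambda<1$, with $\Lambda>1$. We claim that
$$\|\psi_E\|_L^2=L^{1-\nu+o(1)},\qquad\|u\|_L^2=L^{1+\nu+o(1)}.\tag{4.2}$$
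Let $x_n\le L<x_{n+1}$, so that $L=\Lambda^{n+o(n)}$. By (2.3), each of the two squared norms is at most
$$C\sum_{j\le n}x_{j+1}|\chi(j)|^2 .$$
For any $0<\eta<1$ and $n'=[(1-\eta)n]$, it is at least
$$c\,(x_n-x_{n'})\min_{n'\le j\le n}|\chi(j)|^2 .$$
Letting $n\to\infty$ and then $\eta\to0$ proves (4.2). So $\psi_E$ is subordinate and not in $\ell^2$, and statement (b) applies.

For the dimension we use [12, Theorem 1.2]. Let $u_1$ satisfy the boundary condition and let $u_2$ be the complementary solution. For $0<\alpha<1$,
$$\limsup_{\varepsilon\downarrow0}\frac{\mu_\tau(E-\varepsilon,E+\varepsilon)}{\varepsilon^\alpha}=\infty\iff\liminf_{L\to\infty}\frac{\|u_1\|_L}{\|u_2\|_L^{\alpha/(2-\alpha)}}=0 .$$
For a.e. $\tau$ and $\mu_\tau$-a.e. $E$ in our set, $u_1$ is a multiple of $\psi_E$. By (4.2), the condition on the right holds for $\alpha>1-\nu$ and fails for $\alpha<1-\nu$. This is (1.6). ∎

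### 4.2. Theorem 1.3 in $(-2,2)$

The gaps may now repeat on one scale, so we average over many lacunary scales. Put $A=3/\epsilon^2$. For large $J$ let $r=[J^{1/4}]$, let $N_i$ be the least multiple of $r$ with $N_i\ge\exp(A^i)$, and set
$$\mathcal N_J=\{N_i:\ 2^J\le i<2^{J+1}\}.$$

The number $m\cdot\ell^{(b)}/|m|$ is a weighted mean of the gaps in block $b$. If all indices of the block lie in $[\sqrt{N_i},N_i]$, this mean belongs to $[N_i^{\epsilon/2},N_i^{1/\epsilon}]$. These intervals are disjoint for different $i$. The remaining blocks form a fraction at most $(\sqrt{N_i}+r)/N_i\le2^{-J}$ of the blocks $b\le N_i/r$. Therefore
$$Q(\mathcal N_J,r)\le2^{1-J},$$
and (3.2) is summable in $J$.

Since $\inf|v_n|>0$, we have $\Gamma_n\ge2\delta n$ for some $\delta>0$. By Proposition 3.1 and Borel–Cantelli, for a.e. $k$ and every large $J$ there is an $n(J)\in\mathcal N_J$ with
$$|D_{n(J)}|\ge e^{\delta n(J)} .$$
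If $x_{n(J)}<y\le x_{n(J+1)}$, then
$$\ln y\le CA^{2^{J+2}}\le C(\ln n(J))^4 .$$
Lemma 2.2 now gives, for large $y$,
$$|\psi_E(y)|\le C(E)\,y^4\exp\big(-\delta e^{c(\ln y)^{1/4}}\big).$$
This decays faster than any power, and (a) applies.

### 4.3. Theorem 1.4 in $(-2,2)$

We need one arithmetic estimate, proved in Appendix 2.

**Lemma 4.1.** *Let $x_j$ be the $j$-th prime. If $n$ is a sufficiently large multiple of $r$ and $3\le r\le(\ln\ln n)^{1/3}$, then*
$$Q(\{n\},r)\le Cr(\ln n)^{-1/(2r)} .$$

Apply Proposition 3.1 with $\delta$ fixed, letting $n\to\infty$ and then $r\to\infty$. Together with (4.1), this proves the convergence in measure.

Next let $r_j=[j^{1/8}]$, and let $n_j$ be the least multiple of $r_j$ with $n_j\ge\exp(e^{\sqrt j})$. Then (3.2) is at most
$$Ce^{-\delta r_j/24}+Cr_j\exp\big(Cj^{1/4}-\tfrac12j^{3/8}\big),$$
which is summable. With $\delta$ as in 4.2, we get $|D_{n_j}|\ge e^{\delta n_j}$ for a.e. $k$ and all large $j$.

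Since $\ln x_{n_{j+1}}\sim\ln n_j$, we have $n_j\ge y^{1-o(1)}$ for $x_{n_j}<y\le x_{n_{j+1}}$. Lemma 2.2 gives $|\psi_E(y)|\le\exp(-y^{1-o(1)})$, and (a) applies.

### 4.4. Energies outside $[-2,2]$

In both Theorems 1.3 and 1.4 we have $cn\ln n\le x_n\le n^C$ for large $n$. Let $D_n^0$ be the determinant $D_n$ with $V$ replaced by $0$. If $|E|=2\cosh\varkappa>2$, then $|D_n^0|\ge e^{\varkappa x_n}$.

Remove the barriers one at a time. Each removal multiplies the determinant by $1-v_ig_i(E)$, where $g_i$ is a diagonal element of a finite-volume resolvent. By (A1.1) below and the inequality between the geometric and arithmetic means,
$$\int_{-R}^R|D^0_n/D_n|^{1/(2n)}dE\le C_R .$$
Thus $|D_n|\ge e^{-n\sqrt{\ln n}}|D_n^0|$ outside a subset of $[-R,R]$ of measure $C_Re^{-\sqrt{\ln n}/2}$.

These measures are summable along $n_j=[e^{j^3}]$. So for a.e. $|E|>2$ we have $|D_{n_j}|\ge e^{n_j}$ for all large $j$. Since $\ln n_{j+1}\sim\ln n_j$, Lemma 2.2 gives the decay claimed in each theorem. Statement (a) completes the proofs of Theorems 1.3 and 1.4. ∎

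## Appendix 1

We prove Lemmas 2.1 and 2.2. Both rest on the weak type bound for Borel transforms [16]. If $g(E)$ is the boundary value of a matrix element, between unit vectors, of the resolvent of a self-adjoint operator, then $|\{E:|g(E)|>t\}|\le C/t$ with an absolute constant. In particular,
$$\int_{-R}^R(1+|g|)^{1/2}dE\le C_R .\tag{A1.1}$$

*Proof of Lemma 2.1.* Write $D[a,z]=\det(E-H_{[a,z]})$, with $D[a,a-1]=1$, and $G_{[a,z]}=(H_{[a,z]}-E)^{-1}$. For $z>a$,
$$T[a,z]=\begin{pmatrix}D[a,z]&-D[a+1,z]\\D[a,z-1]&-D[a+1,z-1]\end{pmatrix}.$$
By Cramer's rule, apart from finitely many $E$,
$$G_{[a,z]}(y,y)=-\frac{D[a,y-1]\,D[y+1,z]}{D[a,z]},\qquad a\le y\le z.\tag{A1.2}$$

For block $b$ put $y=x_{(b-1)r}+1$, $a=y+1$ and $z=x_{br}$. Since $r\ge3$, we have $z>a$. Define
$$g_0=G_{[1,z]}(y,y),\quad g_1=G_{[a,z]}(a,a),\quad g_2=G_{[a,z]}(z,z),\quad g_3=G_{[a,z-1]}(a,a).$$
By (A1.2), the entries of $T[a,z]$ have moduli $|D[a,z]|$ times $1$, $|g_1|$, $|g_2|$ and $|g_2g_3|$. Also by (A1.2),
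$$|D[a,z]|=|g_0|\,\frac{|D[1,z]|}{|D[1,y-1]|}.$$
The matrices $T^{(b)}$ and $T[a,z]$ differ by one bounded factor. Hence, with $D_0=1$,
$$\|T^{(b)}\|\le C\,\frac{|D_{br}|}{|D_{(b-1)r}|}\prod_{i=0}^3(1+|g_{b,i}|),$$
where we have restored the index $b$.

Multiply over $b\le B$. The determinants telescope, and the inequality between the means gives
$$e^{Z_n/8B}\le C\prod_{b,i}(1+|g_{b,i}|)^{1/8B}\le\frac C{4B}\sum_{b,i}(1+|g_{b,i}|)^{1/2}.$$
Integrate using (A1.1), noting that $dk$ and $dE$ are comparable on $I$. ∎

*Proof of Lemma 2.2.* For a.e. $E$ all the limits
$$G(x,y)=\langle\delta_x,(H-E-i0)^{-1}\delta_y\rangle$$
exist, and no $D_n(E)$ vanishes. The set where $|G(x,y)|>(xy)^2$ has measure at most $C(xy)^{-2}$. By Borel–Cantelli, for a.e. $E$ we have $|G(x,y)|\le C(E)(xy)^2$ for all $x,y$.

Set $\psi_E(0)=-1$ and $\psi_E(y)=G(1,y)$ for $y\geq1$. This is a nonzero solution of (2.1). For $y>X=x_n$, the resolvent identity gives
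$$G(1,y)=-G_{[1,X]}(1,X)\,G(X+1,y).$$
Since $|G_{[1,X]}(1,X)|=|D_n|^{-1}$ and $X+1\le y$, the lemma follows. ∎

## Appendix 2

We prove Lemma 4.1. Put $X=x_n$ and $L=(\ln X)^{1+1/(2r)}$.

We first bound the number of prime patterns. Let $0=h_0<h_1<\dots<h_r\le L$ and $z=\sqrt X$. Consider the integers $q\in(z,X]$ for which all $q+h_i$ are prime. They avoid $s=r+1$ residue classes modulo each prime $p\in(L,z]$. By the large sieve [11, Theorem 7.14], their number is at most $2X/\mathcal L$, where
$$\mathcal L=\sideset{}{'}\sum_{d\le z}\mu^2(d)\prod_{p\mid d}\frac s{p-s}.$$
Here $\mu$ is the Möbius function, and the prime restricts the sum to integers with no prime factor $\le L$.

We have $s/(p-s)=\sum_{a\ge1}(s/p)^a$, and the $s$-fold divisor function satisfies $\tau_s(p^a)\le s^a$. Using Mertens' theorem in the last step,
$$\mathcal L\ge\sideset{}{'}\sum_{d\le z}\frac{\tau_s(d)}d\ge\Big(\sideset{}{'}\sum_{d\le z^{1/s}}\frac1d\Big)^s\ge\Big(\frac{\ln z}{s}\prod_{p\le L}\Big(1-\frac1p\Big)\Big)^s\ge\Big(\frac{c\ln X}{s\ln L}\Big)^s .$$
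So a given pattern occurs for at most
$$\sqrt X+2X\Big(\frac{Cr\ln L}{\ln X}\Big)^{r+1}\tag{A2.1}$$
values of $q\le X$, with $C$ an absolute constant.

Now fix $m$ and $t$, and count the blocks $b\le n/r$ with $m\cdot\ell^{(b)}=t$.

At most $X/L$ blocks have total length greater than $L$. For the others, $\ell^{(b)}\in[1,L]^r$, and the equation $m\cdot\ell^{(b)}=t$ leaves at most $L^{r-1}$ possibilities for this vector. A block $b\ge2$ is determined by the prime $q=x_{(b-1)r}$, so (A2.1) bounds the number of such blocks with a given vector of gaps.

Under our restriction on $r$,
$$L^{r-1}\le(\ln X)^{r-1/2}=X^{o(1)},\qquad (Cr\ln L)^{r+1}=(\ln X)^{o(1)}.$$
The total count is therefore at most
$$1+\frac XL+X^{1/2+o(1)}+X(\ln X)^{-3/2+o(1)}\le\frac{2X}L$$
for large $n$. By Chebyshev's bound, each block has weight $r/n\le Cr(\ln X)/X$. The lemma follows. ∎

## Appendix 3

We show that $\ell_n\to\infty$ does not suffice for localization, even when $x_n$ grows slowly.

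**Proposition A3.1.** *Let $v_n=v\ne0$. Define $N_0=0$ and $N_s=N_{s-1}+[\exp(N_{s-1}^2)]$, and let $\ell_n=s$ for $N_{s-1}<n\le N_s$. Then for a.e. $\tau$ the spectrum in $(-2,2)$ is purely singular continuous.*

*Proof.* There is no absolutely continuous spectrum, by [21].

Let $k/\pi$ be irrational, and put $\beta=v/(2\sin k)$. On the $s$-th stretch, (1.7) iterates a single bounded matrix of determinant $1$ and trace $2\cos ks-2\beta\sin ks$. For infinitely many $s$ this trace lies in $[-1,1]$. For such $s$, all powers of the matrix and of its inverse are bounded by a constant depending only on $k$ and $v$.

Every nonzero solution then satisfies $|\chi(n)|\ge ce^{-CN_{s-1}}$ throughout the stretch, which contains $[\exp(N_{s-1}^2)]$ barriers. By (2.3) the solution is not in $\ell^2$. The remaining energies form a countable set, which is $\mu_\tau$-null for a.e. $\tau$. ∎
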